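# Reconstruction thresholds and capacity criteria for spin $O(N)$ models on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spin $O(N)$ model, $N\ge2$, on an arbitrary tree of bounded degree. With $\theta$ denoting the nearest-neighbor correlation, we prove that the mutual information between the root and generation $n$ is comparable to their effective conductance, when the edges at depth $k$ have conductance $\theta^{2k}$. The Kesten–Stigum bound is therefore the exact reconstruction threshold for the XY model, the Heisenberg model and all higher $N$, and the critical case is decided too. Consequently, angular synchronization with von Mises noise on a sparse random graph of mean degree $d$ is possible if and only if $d\theta^2>1$. We also show that the largest influence of an arbitrary boundary condition is comparable to an $L^3$-capacity. This characterizes Gibbs uniqueness and answers two questions of Pemantle and Steif. The proof of the $L^3$-capacity estimate adapts the ratio bounds by which Biskup and Huang control a hierarchical renormalization group flow without linearizing it.

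## 1. Introduction and results

### 1.1 The model and assumptions

This paper asks how far information about a continuous spin travels along a tree. Fix $N\ge2$ and $\beta>0$. Let $\mathbb S$ be the unit sphere of $\mathbb R^N$, with uniform probability measure $\sigma$. Let $T$ be a tree with root $o$. We write $|v|$ for the depth of $v$, $\Gamma_n$ for the set of vertices of depth $n$, and $v\to w$ if $w$ is a child of $v$.

Given $\xi\in\mathbb S^{\Gamma_n}$, set $S_v:=\xi_v$ on $\Gamma_n$ and consider the law
$$
P_n^\xi(\mathrm dS):=\frac1{Z_n^\xi}\exp\Bigl\{\beta\sum_{|v|<n}\,\sum_{v\to w}S_v\cdot S_w\Bigr\}\prod_{|v|<n}\sigma(\mathrm dS_v).\tag{1.1}
$$
A *Gibbs state* is a law on $\mathbb S^T$ that has these measures as its conditional distributions. The cases $N=2$ and $N=3$ are the XY and Heisenberg models.

**Assumption 1.1.** *Each vertex of $T$ has at least one and at most $B$ children.*

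The lower bound is harmless, because finite branches integrate out. Define
$$
\Phi(r):=\int e^{ry_1}\sigma(\mathrm dy),\qquad \rho_N(r):=\frac{\Phi'(r)}{\Phi(r)}=\frac{I_{N/2}(r)}{I_{N/2-1}(r)},\qquad\theta:=\rho_N(\beta),\tag{1.2}
$$
where $I_\nu$ is the modified Bessel function. One Gibbs state is the *free state* $P$. It is the tree-indexed Markov chain in which $S_o$ is uniform and a child of a spin $x$ has the von Mises–Fisher density $y\mapsto e^{\beta x\cdot y}/\Phi(\beta)$. This density has mean $\theta x$.

The geometry of $T$ enters through two energies. A *unit flow* is a function $\mu\ge0$ on $T$ with $\mu(o)=1$ and $\mu(v)=\sum_{v\to w}\mu(w)$. For $j=2,3$ let
$$
\mathcal E^{(j)}_n:=\min_\mu\sum_{1\le|v|\le n}\mu(v)^j\,\theta^{-2|v|},\qquad \mathcal E^{(j)}:=\lim_{n\to\infty}\mathcal E_n^{(j)}.\tag{1.3}
$$
In terms of the branching number $\operatorname{br}(T)$, the energy $\mathcal E^{(2)}$ is finite if $\theta^2\operatorname{br}(T)>1$ and infinite if $\theta^2\operatorname{br}(T)<1$. The same holds for $\mathcal E^{(3)}$ with $\theta$ in place of $\theta^2$; see [PP, Section 3].

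### 1.2 Reconstruction

The reconstruction problem asks whether, under $P$, the spins of generation $n$ retain information about $S_o$ as $n\to\infty$. Linear statistics show that they do when $\theta^2\operatorname{br}(T)>1$, which is the Kesten–Stigum bound. Our main result says that no other statistic does better. We write $\mathcal I$ for mutual information under $P$.

**Theorem 1.2 (Reconstruction).** *There are $c,C\in(0,\infty)$, depending only on $N$, $\beta$ and $B$, such that for all $n\ge1$,*
$$
\frac{c}{\mathcal E^{(2)}_n}\le \mathcal I(S_o;S_{\Gamma_n})\le\frac{C}{\mathcal E_n^{(2)}}.\tag{1.4}
$$
*The free state is an extremal Gibbs state if and only if $\mathcal E^{(2)}=\infty$.*

On the $b$-ary tree the free state is thus extremal exactly when $b\theta^2\le1$, for every $b$ and $N$. At $b\theta^2=1$ the information is of order $1/n$.

### 1.3 Synchronization on sparse graphs

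For $N=2$ or $4$, the sphere is the group of unit complex numbers or unit quaternions. Let $X_1,\dots,X_n$ be independent uniform elements of it, and take an independent Erdős–Rényi graph $G(n,d/n)$. For each edge $u<v$ we observe
$$
Y_{uv}:=X_uZ_{uv}X_v^{-1},\tag{1.5}
$$
where the $Z_{uv}$ are independent with density $e^{\beta\operatorname{Re}z}/\Phi(\beta)$. Set $Y_{vu}:=Y_{uv}^{-1}$ and $Z_{vu}:=Z_{uv}^{-1}$ on edges, and $Y_{uv}:=0$ on non-edges. The quantity
$$
m_n:=E\bigl|E(X_1X_2^{-1}\mid Y)\bigr|^2
$$
measures how well a typical relative position can be estimated.

**Theorem 1.3 (Synchronization).** *If $d\theta^2\le1$, then $m_n\to0$. If $d\theta^2>1$, then $\liminf_n m_n>0$.*

### 1.4 Arbitrary boundary conditions

Theorem 1.2 concerns boundary conditions that are typical under $P$. Our last result treats the worst case. Let $f_o^\xi$ be the density of $S_o$ under $P^\xi_n$, and let $\langle-\rangle_n^+$ denote expectation for $\xi\equiv e_1$.

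**Theorem 1.4 (Boundary influence).** *There are $c,C\in(0,\infty)$, depending only on $N$, $\beta$ and $B$, such that for all $n\ge1$,*
$$
\frac c{\sqrt{\mathcal E^{(3)}_n}}\le\langle S_o\cdot e_1\rangle_n^+\le\sup_\xi\|f_o^\xi-1\|_\infty\le\frac C{\sqrt{\mathcal E_n^{(3)}}}.\tag{1.6}
$$
*The Gibbs state is unique if and only if $\mathcal E^{(3)}=\infty$.*

Hence no boundary condition beats the aligned one by more than a constant factor. In particular, whenever some Gibbs state breaks the symmetry, aligned boundary conditions break it as well. This proves [PS, Conjecture 1.5] for trees, a case posed there as a separate problem. Uniqueness for $\theta\operatorname{br}(T)<1$ is [PS, Conjecture 1.9].

### 1.5 Summary and main ideas

The root density is produced by alternating two operations: convolution with a fixed kernel and pointwise multiplication. The same pair drives the hierarchical renormalization group in Biskup and Huang [BH2], which builds on [BH1, Lemma 4.2].

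They track the largest ratio of consecutive Fourier coefficients. This ratio is subadditive under products. Convolution multiplies it by at most the first eigenvalue, because the ratio of consecutive eigenvalues is largest at the lowest frequency. The linearized estimate is therefore valid globally, and a gain at the next order settles the critical case.

Their argument needs positive coefficients, which we have only for aligned boundary conditions. For Theorem 1.4 we keep the scheme and change the tracked quantity. The proof of Theorem 1.2, for typical boundary conditions, has a similar structure.

- **Typical boundary conditions.** We track relative entropy. The comparison of eigenvalue ratios survives logarithmic differentiation in the coupling (Lemma 3.3). This lets us integrate Beckner's log-Sobolev inequality without loss and gives contraction by exactly $\theta^2$.
- **Arbitrary boundary conditions.** We track ratios of values rather than coefficients, and prove contraction by exactly $\theta$ with a maximum principle.
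- **Aligned boundary conditions.** We run the ratio argument on Taylor coefficients.

We do not determine the optimal accuracy above the threshold, and Theorem 1.3 makes no claim about running time.

### 1.6 Outline

Section 2 reviews earlier work. Section 3 states the two contraction theorems and proves the first. Sections 4 and 5 deduce the main results. The proof of the second contraction theorem is deferred to Section 6.

## 2. Connections and references

### 2.1 Information flow on trees

The sufficient condition for reconstruction goes back to Kesten and Stigum [KS]. For the Ising model it was shown to be sharp by Bleher, Ruiz and Zagrebnov [BRZ] on regular trees, and by Evans, Kenyon, Peres and Schulman [EKPS] in general. Pemantle and Peres [PP] found the capacity criterion at the critical point. Sharpness depends on the model. It fails for Potts models with five or more states, and for three and four states it was established at large degrees in [Sl, MSS].

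Broadcasting on spheres was studied by Eldan, Mikulincer and Pieters [EMP]. They obtained the threshold for the wrapped Gaussian kernel on the circle, and non-matching bounds for more general kernels. To our knowledge, the threshold of the model (1.1) was not known for any $N\ge2$.

That entropy contraction implies non-reconstruction is a known principle [FK, GP]. For heat kernels on spheres, the sharp contraction follows from the classical log-Sobolev inequality. The von Mises–Fisher kernel is a mixture of heat kernels [HW], but averaging their constants gives strictly more than $\theta^2$. We instead follow the differentiation argument of Gross [Gr] in the coupling parameter.

### 2.2 Synchronization

Angular synchronization was analyzed by Singer [Si]. See [JMR] for dense observations and [AMMSS] for lattices. In the associated diluted vector spin glass, $d\theta^2=1$ is the instability point found by the replica method [Co]. The new part of Theorem 1.3 is impossibility up to and including this point. The positive part is the self-avoiding walk estimator, as used by Hopkins and Steurer [HS].

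### 2.3 Uniqueness and robust transitions

For the Ising model, the uniqueness threshold on general trees is due to Lyons [Ly], and the $L^3$-capacity criterion to [PP]. Both use monotonicity in the boundary condition.

For $N\ge2$, Pemantle and Steif [PS] showed that $\theta\operatorname{br}(T)=1$ is the threshold for a *robust* transition, meaning one that survives an arbitrary weakening of the boundary couplings. They reduced general boundary conditions to aligned ones only for $N=2$. Robust and ordinary transitions differ for Potts models [PS] and for some generalized clock models [KSch]. The robust threshold also appears in recent work on sampling the XY model [Mi].

The two-point maximum principle of Section 6 is modeled on the modulus of continuity estimates of Andrews and Clutterbuck [AC].

## 3. Flow of the root density

### 3.1 Representation as a recursion

Define
$$
K_rf(x):=\frac1{\Phi(r)}\int e^{rx\cdot y}f(y)\,\sigma(\mathrm dy),\qquad K:=K_\beta .
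$$
Fix $n$ and $\xi$. For $|v|<n$, let $f_v$ be the density of $S_v$ in the model restricted to $v$ and its descendants. For $|w|=n$, interpret $Kf_w(x)$ as $e^{\beta x\cdot\xi_w}/\Phi(\beta)$. Integrating out the children gives
$$
f_v\propto\prod_{v\to w}Kf_w .\tag{3.1}
$$
For a positive continuous probability density $f$, set
$$
\operatorname{Ent}(f):=\int f\log f\,\mathrm d\sigma,\qquad L(f):=\sup_{x\ne x'}\frac{1}{|x-x'|}\log\frac{f(x)}{f(x')},
$$
where $|x-x'|$ is the Euclidean distance in $\mathbb R^N$. The functional $L$ is subadditive under products, and $L(Kf_w)\le\beta$. Hence
$$
L(f_v)\le B\beta,\qquad|\log f_v|\le2B\beta,\qquad|\log Kf_w|\le2\beta.\tag{3.2}
$$

### 3.2 Results for a single iteration

Both theorems concern positive continuous probability densities $f$.

**Theorem 3.1 (Entropy contraction).** *We have $\operatorname{Ent}(Kf)\le\theta^2\operatorname{Ent}(f)$. Moreover, for each $M>1$ there is $\kappa=\kappa(N,\beta,M)>0$ such that $M^{-1}\le f\le M$ implies*
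$$
\operatorname{Ent}(Kf)\le\frac{\theta^2\operatorname{Ent}(f)}{1+\kappa\operatorname{Ent}(f)}.\tag{3.3}
$$

**Theorem 3.2 (Ratio contraction).** *We have $L(Kf)\le\theta L(f)$. Moreover, for each $h_0>0$ there is $\kappa=\kappa(N,\beta,h_0)>0$ such that $L(f)\le h_0$ implies*
$$
L(Kf)\le\frac{\theta L(f)}{\sqrt{1+\kappa L(f)^2}}.\tag{3.4}
$$

Testing on $f=1+\epsilon x_1$ shows that the constants $\theta^2$ and $\theta$ are optimal.

### 3.3 Bounds on eigenvalue ratios

By the Funk–Hecke formula, $K_r$ multiplies spherical harmonics of degree $\ell$ by $\lambda_\ell(r):=I_{\ell+N/2-1}(r)/I_{N/2-1}(r)$. Thus
$$
\lambda_{\ell+1}/\lambda_\ell=\rho_{N+2\ell}.\tag{3.5}
$$

**Lemma 3.3.** *For every $N\ge2$, the function $\rho_{N+2}/\rho_N$ is less than $1$ and has positive derivative on $(0,\infty)$. Consequently, $\gamma_\ell:=\lambda_\ell'/\lambda_\ell$ obeys*
$$
\gamma_\ell-\ell\gamma_1\ge\gamma_2-2\gamma_1>0,\qquad\ell\ge2.\tag{3.6}
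$$

*Proof.* With $\nu:=N/2$, the function equals $I_{\nu-1}I_{\nu+1}/I_\nu^2$. By [Wa, §5.41],
$$
I_\mu(r)I_{\mu'}(r)=\sum_{k\ge0}\frac{\Gamma(\mu+\mu'+2k+1)\,(r/2)^{\mu+\mu'+2k}}{k!\,\Gamma(\mu+\mu'+k+1)\Gamma(\mu+k+1)\Gamma(\mu'+k+1)}.
$$
So the function is the average of $(\nu+k)/(\nu+k+1)$ under weights on $k$ proportional to the terms of the series for $I_\nu^2$. It is therefore less than $1$. Its derivative is the covariance of this strictly increasing sequence with $2k/r$, which is positive.

By (3.5), $\gamma_{\ell+1}-\gamma_\ell=(\log\rho_{N+2\ell})'$ is then strictly increasing in $\ell$. As $\gamma_0=0$, we get (3.6). ∎

### 3.4 Proof of Theorem 3.1

Norms and inner products below are those of $L^2(\sigma)$. For a smooth function $g$, let $g=\sum_\ell g_\ell$ be its decomposition into spherical harmonics, and put $g^\perp:=\sum_{\ell\ge2}g_\ell$. The inequality of Beckner [Be], due to Weissler [We] for the circle, states that
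$$
\mathcal D(g):=2\sum_{\ell\ge1}\ell\,\|g_\ell\|^2-\int g^2\log\frac{g^2}{\|g\|^2}\,\mathrm d\sigma\ \ge\ 0.\tag{3.7}
$$
The critical case needs a remainder term of the quartic kind studied in [Fr]. As in [BH2, Section 3.5], it comes from comparing the second harmonic with the square of the first.

**Lemma 3.4.** *For each $M>1$ there is $c=c(N,M)>0$ such that every smooth $g$ with $\|g\|=1$ and $M^{-1}\le g\le M$ obeys*
$$
\mathcal D(g)+\|g^\perp\|^2\ge c\operatorname{Ent}(g^2)^2.
$$

*Proof.* After a rotation, $g=a+bx_1+g^\perp$ with $|a|\le1$ and $|b|\le\sqrt N$. The function $Y:=Nx_1^2-1$ is a harmonic of degree two.

On a fixed interval around zero, $\epsilon\mapsto\mathcal D(g+\epsilon Y)$ is non-negative, and its first two derivatives are bounded by a constant $C=C(N,M)$. Its derivative at zero is
$$
D_1=8\langle g^\perp,Y\rangle-4\langle g\log g,Y\rangle .
$$
Taylor's formula at $\epsilon=-D_1/C'$, with $C'$ large, gives $D_1^2\le C\mathcal D(g)$.

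Extend $x\log x$ from $[M^{-1},M]$ to a $C^2$ function $\phi$ on $\mathbb R$ with $M^{-1}\le\phi''\le M$. Then $|\phi(g)-\phi(a+bx_1)|\le C|g^\perp|$. The function $t\mapsto\phi(a+bt)-b^2t^2/(2M)$ is convex, so its even part is non-decreasing in $|t|$. Since $Y$ is even, has mean zero and increases with $|x_1|$, Chebyshev's correlation inequality yields
$$
\langle\phi(a+bx_1),Y\rangle\ge\frac{b^2}{2M}\langle x_1^2,Y\rangle=\frac{N\operatorname{Var}_\sigma(x_1^2)}{2M}\,b^2 .
$$
Combining these bounds, $b^2\le C(\|g^\perp\|+\mathcal D(g)^{1/2})$. The claim follows because $\|g^\perp\|\le1$ and
$$
\operatorname{Ent}(g^2)\le\operatorname{Var}_\sigma(g^2)\le4M^2\operatorname{Var}_\sigma(g)\le4M^2\bigl(b^2+\|g^\perp\|^2\bigr).\qquad∎
$$

*Proof of Theorem 3.1.* For $p\in\mathbb R^N$ let $w(p):=\Phi(|p|)^{-1}\int e^{p\cdot y}f(y)\sigma(\mathrm dy)$, so that $w(rx)=K_rf(x)$. Both $\Phi(|p|)$ and $\Phi(|p|)w(p)$ equal their own Laplacians. Hence
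$$
\operatorname{div}(\Phi^2\nabla w)=0.\tag{3.8}
$$
Fix $r>0$ and define
$$
\mathcal Q(v,v'):=\frac{1}{r^{N-1}\Phi(r)^2}\int_0^r\Phi(s)^2s^{N-1}\int(\nabla v\cdot\nabla v')(sx)\,\sigma(\mathrm dx)\,\mathrm ds .
$$
If $v$ solves (3.8), Green's formula gives $\mathcal Q(v,v')=\int(v'\partial_rv)(rx)\sigma(\mathrm dx)$. As $K_rf$ has integral one, $H(r):=\operatorname{Ent}(K_rf)$ therefore satisfies
$$
H'(r)=\mathcal Q(w,\log w)=4\mathcal Q(\sqrt w,\sqrt w).
$$

Let $g:=\sqrt{K_rf}$. The function $v(sx):=\sum_{\ell\le m}\lambda_\ell(s)\lambda_\ell(r)^{-1}g_\ell(x)$ solves (3.8), since it has the same form as $w$. Green's formula shows that $\mathcal Q(v,\sqrt w)$ and $\mathcal Q(v,v)$ both equal $\sum_{\ell\le m}\gamma_\ell(r)\|g_\ell\|^2$. Apply the Cauchy–Schwarz inequality, let $m\to\infty$ and use (3.6) to obtain
$$
H'\ge4\sum_\ell\gamma_\ell\|g_\ell\|^2\ge2\gamma_1\bigl[H+\mathcal D(g)\bigr]+4(\gamma_2-2\gamma_1)\|g^\perp\|^2 .\tag{3.9}
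$$
Here $\gamma_1=\rho_N'/\rho_N$ is positive, because $\rho_N'$ is a variance.

We may assume $H(\beta)>0$, and then $H>0$ on $[\beta,\infty)$. By (3.7) and (3.9), $\rho_N^2/H$ is non-increasing there. It tends to $1/\operatorname{Ent}(f)$, because $\rho_N(r)\to1$ and $K_rf\to f$ uniformly. This proves the first claim.

If $M^{-1}\le f\le M$, the same bounds hold for $g$. Lemma 3.4 and (3.9) then give $(\rho_N^2/H)'\le-\kappa$ on $[\beta,\beta+1]$, for some $\kappa(N,\beta,M)>0$. Thus $\theta^2/H(\beta)\ge\kappa+1/\operatorname{Ent}(f)$, which is (3.3). ∎

## 4. Reconstruction and synchronization

### 4.1 From recursions to energies

The next lemma is a form of [PP, Theorem 3.2]. For $j=1,2$, let
$$
\varphi_j(x):=\frac{\theta^{2/j}\,x}{(1+x^j)^{1/j}},\qquad\varphi_j(\infty):=\theta^{2/j}.
$$

**Lemma 4.1.** *Suppose that $x_v=\infty$ on $\Gamma_n$ and $0\le x_v\le\sum_{v\to w}\varphi_j(x_w)$ for $|v|<n$. Then $x_o\le(\mathcal E_n^{(j+1)})^{-1/j}$. If instead $x_v\ge\sum_{v\to w}\varphi_j(x_w)$, the conclusion is reversed. Moreover, if $\mathcal E^{(j+1)}=\infty$, then the same is true of the subtree rooted at any vertex.*

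*Proof.* Let $E_v$ be the minimal energy (1.3), with exponent $j+1$, of the subtree rooted at $v$ and truncated at $\Gamma_n$. Then $E_v=0$ on $\Gamma_n$ and
$$
E_v=\min\sum_{v\to w}\mu_w^{j+1}\theta^{-2}(1+E_w),
$$
where the minimum is over probability vectors $(\mu_w)$. Hölder's inequality evaluates it as
$$
E_v^{-1/j}=\sum_{v\to w}\varphi_j(E_w^{-1/j}).
$$
As $\varphi_j$ is increasing and vanishes only at zero, all three claims follow by induction. ∎

### 4.2 Proof of Theorem 1.2

*Upper bound.* Sample $\xi=S_{\Gamma_n}$ from $P$, and let $\xi^v$ be its restriction to the descendants of $v$. Then $f_v$ is the conditional density of $S_v$ given $\xi^v$. For $v\to w$, the conditional density of $S_v$ given $\xi^w$ is $Kf_w$.

The variables $\xi^w$ are conditionally independent given $S_v$, so mutual information is subadditive:
$$
\mathcal I_v:=\mathcal I(S_v;\xi^v)=E\operatorname{Ent}(f_v)\le\sum_{v\to w}E\operatorname{Ent}(Kf_w).\tag{4.1}
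$$
For $|w|<n$, use (3.2), (3.3) and Jensen's inequality to bound the summand by $\theta^2\mathcal I_w/(1+\kappa\mathcal I_w)$. For $|w|=n$ the summand is at most $2\beta$, and we decrease $\kappa$ so that $2\beta\le\theta^2/\kappa$. Lemma 4.1 with $j=1$ and $x_v:=\kappa\mathcal I_v$ gives the upper bound in (1.4).

*Lower bound.* This is the second moment argument of [EKPS]. Let $\mu$ attain $\mathcal E^{(2)}_n$ and put $W:=\theta^{-n}\sum_{|v|=n}\mu(v)S_v$. Since $E(S_v\cdot S_{v'})=\theta^{\operatorname{dist}(v,v')}$, we have
$$
E(W\cdot S_o)=1,\qquad E|W|^2=1+(1-\theta^2)\mathcal E_n^{(2)}.
$$
The Pinsker and Cauchy–Schwarz inequalities yield
$$
2\mathcal I_o\ge E\bigl|E(S_o\mid S_{\Gamma_n})\bigr|^2\ge\frac1{1+\mathcal E^{(2)}_n}.\tag{4.2}
$$
As $\mathcal E_n^{(2)}\ge1/B$, this completes (1.4).

*Extremality.* A Gibbs state is extremal exactly when its tail $\sigma$-field is trivial [Ge, Theorem 7.7]. If $\mathcal E^{(2)}<\infty$, then (4.2) and backward martingale convergence show that the conditional mean of $S_o$ given the tail is not identically zero. Since $E S_o=0$, the tail is non-trivial.

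If $\mathcal E^{(2)}=\infty$, then $\mathcal I_v\to0$ for every fixed $v$, by (1.4) and the last claim of Lemma 4.1. By the Markov property, the mutual information between the spins of depth at most $k$ and those of depth at least $n$ is bounded by $\sum_{|v|=k}\mathcal I_v$. So the tail is independent of every local event, and hence trivial. ∎

### 4.3 Proof of Theorem 1.3

*The case $d\theta^2\le1$.* Fix $k$ and reveal, in addition to $Y$, all $X_v$ at graph distance at least $k$ from vertex $1$. This can only increase $m_n$. With probability tending to one, $X_2$ is revealed and the ball of radius $k$ around $1$ is a tree. The law of this ball converges to that of a Poisson($d$) Galton–Watson tree cut at depth $k$.

On this tree, let $S_v$ be the product of the $Y$'s along the path from $1$ to $v$, multiplied on the right by $X_v$. Then $S_1=X_1$ and $S_w=S_vZ_{vw}$, so $S$ has the free law. Given $S$, the $Y$'s on the tree are independent and uniform. The remaining observations involve only revealed spins. The first inequality in (4.2) thus gives
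$$
\limsup_n m_n\le2E\operatorname{Ent}(f^{(k)}),
$$
where $f^{(k)}$ is the conditional density of the root spin given the Galton–Watson tree and its spins at depth $k$.

Let $a_k:=E\operatorname{Ent}(Kf^{(k)})$. By (4.1), $E\operatorname{Ent}(f^{(k+1)})\le da_k$. On the event that the root has exactly one child, $f^{(k+1)}$ is distributed as $Kf^{(k)}$, so (3.3) applies with $M=e^{2\beta}$. Off this event we use the first claim of Theorem 3.1. By Jensen's inequality,
$$
a_{k+1}\le d\theta^2a_k-ca_k^2
$$
for some $c>0$. Hence $a_k\to0$, and so $m_n\to0$.

*The case $\alpha:=1/(d\theta^2)<1$.* Let $k:=\lceil(\log n)^2\rceil$. Let $W$ be the average, over self-avoiding paths $\omega$ of length $k$ from $1$ to $2$ in the complete graph, of the ordered product of $nY_{uv}/(d\theta)$ along $\omega$. Since $EZ_{uv}=\theta$, we have $E(W\cdot X_1X_2^{-1})=1$.

For two independent uniform paths $\omega,\omega'$, integrating out the edges used only once gives
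$$
E|W|^2\le E\,(n\alpha)^{|\omega\cap\omega'|}\le\sum_{A\subseteq\omega}(n\alpha)^{|A|}\,\mathbb P(A\subseteq\omega'),
$$
where, by symmetry, $\omega$ may be fixed on the right.

The term $A=\omega$ is at most $2n\alpha^k$, which tends to zero. Any other edge set $A$ consists of an initial and a final segment, possibly empty, and some number $m$ of further segments. It covers $|A|+m$ vertices other than $1$ and $2$. Each further segment has at most $2k$ placements in $\omega'$, so $\mathbb P(A\subseteq\omega')\le2(2k)^mn^{-|A|-m}$ for large $n$. Summing over the positions and lengths of the segments,
$$
E|W|^2\le o(1)+\frac2{(1-\alpha)^2}\sum_{m\ge0}\Bigl(\frac{2k^2}{(1-\alpha)n}\Bigr)^m .
$$
This is bounded, and $m_n\ge1/E|W|^2$ by the Cauchy–Schwarz inequality. ∎

## 5. Boundary influence

### 5.1 Aligned boundary conditions

For $\xi\equiv e_1$, all functions in (3.1) depend only on $t=x_1$. We write $\mathsf K_N$ for the action of $K$ on functions of $t\in[-1,1]$, keeping track of the dimension.

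Let $\mathcal A$ be the class of entire functions $F(t)=\sum_mc_mt^m/m!$ such that $F^{(m)}>0$ on $[-1,1]$ for all $m\ge0$, and such that
$$
\eta(F):=\frac{c_1}{c_0}\qquad\text{and}\qquad\bar\eta(F):=\sup_{m\ge0}\frac{c_{m+1}}{c_m}
$$
are finite. By the Leibniz rule, $\mathcal A$ is closed under products, with
$$
\eta(FG)=\eta(F)+\eta(G),\qquad\bar\eta(FG)\le\bar\eta(F)+\bar\eta(G).\tag{5.1}
$$

**Lemma 5.1.** *Let $F\in\mathcal A$, abbreviate $\eta:=\eta(F)$ and $\bar\eta:=\bar\eta(F)$, and set $\alpha:=\rho_{N+2}(\beta)/\theta<1$. Then $\tilde F:=\mathsf K_NF$ lies in $\mathcal A$, and*
$$
\bar\eta(\tilde F)\le\beta,\qquad\bar\eta(\tilde F)\le\max\{\eta(\tilde F),\alpha\theta\bar\eta\},\qquad\eta(\tilde F)\ge\frac{\theta\eta}{1+\eta\bar\eta e^{\bar\eta^2}}.\tag{5.2}
$$

*Proof.* Write $\Phi(r)=\Psi_N(r^2)$, where $\Psi_N(s)=\sum_ks^k/(4^kk!\,(N/2)_k)$. Then $\Psi_N'=\Psi_{N+2}/(2N)$. The numbers $\pi_m:=\Psi_N^{(m)}(\beta^2)/\Psi_N(\beta^2)$ therefore satisfy $\pi_m\le1$ and $2\beta\pi_{m+1}/\pi_m=\rho_{N+2m}(\beta)$.

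The operator $\mathsf K_N$ sends $e^{ht}$ to $\Psi_N(\beta^2+h^2+2\beta ht)/\Psi_N(\beta^2)$. Differentiating in $t$ and comparing powers of $h$ gives, for polynomial $F$,
$$
\tilde F^{(m)}=\lambda_m(\beta)\,\mathsf K_{N+2m}F^{(m)},\qquad\tilde c_m:=\tilde F^{(m)}(0)=(2\beta)^m\sum_{j\ge0}\frac{c_{m+2j}\,\pi_{m+j}}{j!}.\tag{5.3}
$$
Both identities extend to $F\in\mathcal A$ by Taylor approximation. The first gives $0<\tilde F^{(m)}\le c_0e^{\bar\eta}\bar\eta^m$ on $[-1,1]$, so $\tilde F$ extends to an entire function.

The first identity also shows that $\log\tilde F^{(m)}(x_1)$ is $\beta$-Lipschitz on the unit sphere of $\mathbb R^{N+2m}$. Differentiating at the equator gives $\tilde c_{m+1}\le\beta\tilde c_m$, which is the first bound in (5.2).

For the second bound, compare the series in (5.3) term by term. By Lemma 3.3,
$$
\tilde c_{m+1}\le\rho_{N+2m}(\beta)\,\bar\eta\,\tilde c_m\le\alpha\theta\bar\eta\,\tilde c_m,\qquad m\ge1.
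$$

For the third, note that $\tilde c_1\ge\theta c_1$. Also $c_{2j}\le c_0\eta\bar\eta^{2j-1}$ for $j\ge1$, so $\tilde c_0\le c_0(1+\eta\bar\eta e^{\bar\eta^2})$. ∎

### 5.2 Proof of Theorem 1.4

*Lower bound.* For $|w|=n$, the function $Kf_w\propto e^{\beta t}$ has $\eta=\bar\eta=\beta$. By (5.1) and Lemma 5.1, every $f_v$ lies in $\mathcal A$ and has $\bar\eta(f_v)\le B\beta$. With $C_1:=e^{B^2\beta^2}$, the bounds (5.2) give
$$
\frac{\bar\eta(Kf_v)}{\eta(Kf_v)}\le\max\Bigl\{1,\ \alpha\Bigl(\frac{\bar\eta(f_v)}{\eta(f_v)}+C_1B^2\beta^2\Bigr)\Bigr\}.
$$
Induction with (5.1) now shows that $\bar\eta(f_v)\le R\,\eta(f_v)$ for all $v$, where $R:=1+C_1B^2\beta^2/(1-\alpha)$. So the first ratio controls all the others.

Since $\eta_v:=\eta(f_v)\le B\beta$, for a large constant $\kappa'$ we obtain
$$
\eta(Kf_v)\ge\frac{\theta\eta_v}{1+C_1R\eta_v^2}\ge\frac{\theta\eta_v}{\sqrt{1+\kappa'\eta_v^2}}.
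$$
Enlarge $\kappa'$ so that also $\beta\ge\theta/\sqrt{\kappa'}$. Lemma 4.1 with $j=2$ and $x_v:=\sqrt{\kappa'}\eta_v$ gives $\eta_o\ge(\kappa'\mathcal E_n^{(3)})^{-1/2}$. The Taylor coefficients $c_m$ of $f_o$ are positive, so by (3.2),
$$
\langle S_o\cdot e_1\rangle_n^+\ge c_1/N\ge e^{-2B\beta}\eta_o/N .
$$

*Upper bound.* The middle inequality in (1.6) is immediate. For arbitrary $\xi$, subadditivity gives $L(f_v)\le\sum_{v\to w}L(Kf_w)$. Apply (3.4) with $h_0:=B\beta$, decreasing $\kappa$ so that $\beta\le\theta/\sqrt\kappa$. Lemma 4.1 yields $L(f_o^\xi)\le(\kappa\mathcal E^{(3)}_n)^{-1/2}$. This proves (1.6), because $\|f_o^\xi-1\|_\infty\le e^{2L(f_o^\xi)}-1$ and $L(f_o^\xi)\le B\beta$.

*Uniqueness.* If $\mathcal E^{(3)}<\infty$, any subsequential limit of the aligned measures is a Gibbs state with non-zero magnetization. It therefore differs from $P$.

If $\mathcal E^{(3)}=\infty$, then (1.6) and the last claim of Lemma 4.1 give $\|f_v-1\|_\infty\to0$ uniformly in $\xi$, for each fixed $v$. Under $P_n^\xi$, the spins of depth at most $k$ have density proportional to $\prod_{|v|=k}f_v(S_v)$ with respect to $P$. Hence every Gibbs state equals $P$. ∎

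## 6. Contraction of ratios

It remains to prove Theorem 3.2. Let $u:=\log f$ and $h:=L(f)$; we may assume $0<h<\infty$. Define
$$
U(p):=\log\int e^{p\cdot y+u(y)}\sigma(\mathrm dy),\qquad p\in\mathbb R^N .
$$
Since $|y|=1$, we have
$$
\Delta U+|\nabla U|^2=1,\qquad|\nabla U|\le1.\tag{6.1}
$$
We must bound the increments of $U$ on the sphere of radius $\beta$ centered at the origin. The argument closes only after the center is allowed to move as well.

### 6.1 Preliminary observations

Write $\rho:=\rho_N$ and $\tau(r):=\rho(r)/r$, which is a smooth function of $r^2$.

**Lemma 6.1.** *On $(0,\infty)$ we have $\rho''<0$, $\tau'<0$ and $\tau\ge1/(N+r)$, together with*
$$
\tau''+\frac{N+1}r\,\tau'+2\tau\rho'=0.\tag{6.2}
$$

*Proof.* The equation $\Phi''+(N-1)\Phi'/r=\Phi$ reads $\rho'+\rho^2+(N-1)\tau=1$. Differentiating gives $\rho''+2\rho\rho'+(N-1)\tau'=0$. Since $\rho''=r\tau''+2\tau'$, this is (6.2).

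The expansion $\rho=r/N-r^3/(N^2(N+2))+O(r^5)$ shows that $\rho''<0$ near zero. Suppose that $\rho''$ had a first positive zero. As $(r^2\tau')'=r\rho''$, we would have $\tau'<0$ and hence $\tau''>0$ at that point. Then $\rho'''=-2(\rho')^2-(N-1)\tau''<0$ there, which is impossible at a first zero.

So $\rho''<0$ and $\tau'<0$ throughout. Finally, $\rho'\le\tau$ and $\rho\le1$ give $1\le(N+r)\tau$. ∎

### 6.2 A two-point maximum principle

Let $\mathcal M$ be the set of $(e,q,a,s)$ with $e\in\mathbb S$, $q\perp e$ and $a,s\ge0$. Put
$$
p^\pm:=q+(s\pm a)e,\qquad Q:=U(p^+)-U(p^-),\qquad z:=(q,a),\qquad r:=|z|.
$$
At $s=0$, the points $p^\pm$ range over all pairs of equal length $r$. For a smooth function $V$ of $(|q|^2,a^2,s)$, define
$$
\mathcal HV:=\Delta V+\frac2a\,\partial_aV+2(V+z\cdot\nabla V)\,\partial_sV-2s|\nabla_qV|^2,
$$
where $\Delta$ and $\nabla$ act on $z\in\mathbb R^{N-1}\times\mathbb R$.

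**Lemma 6.2.** *Suppose that $Q-2aV$ has a local maximum on $\mathcal M$ at a point where $a>0$ and $V+z\cdot\nabla V\ge0$. Then $\mathcal HV\ge0$ at that point.*

*Proof.* Let $\psi:=2aV$, $D:=\nabla U(p^+)-\nabla U(p^-)$ and $\Sigma:=\nabla U(p^+)+\nabla U(p^-)$. A subscript $\perp$ denotes the component orthogonal to $e$. Varying $q$, $a$ and $s$ gives
$$
D_\perp=\nabla_q\psi,\qquad\Sigma\cdot e=\partial_a\psi,\qquad D\cdot e\le\partial_s\psi .
$$
The last relation is an inequality because the maximum may occur at $s=0$.

Next rotate $e$ and $q$ together, in the plane spanned by $e$ and a unit vector $e'\perp e$. This leaves $\psi$ unchanged and moves $p^\pm$ with velocity $(s\pm a)e'-(q\cdot e')e$. As $e'$ is arbitrary,
$$
a\Sigma_\perp=(D\cdot e)\,q-sD_\perp .
$$
Combining these relations,
$$
\begin{aligned}
D\cdot\Sigma&=2(D\cdot e)(V+z\cdot\nabla V)-4as|\nabla_qV|^2\\
&\le4a\bigl[(V+z\cdot\nabla V)\partial_sV-s|\nabla_qV|^2\bigr].
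\end{aligned}
$$
By (6.1), $\Delta Q=\Delta U(p^+)-\Delta U(p^-)=-D\cdot\Sigma$. At a maximum, this is at most $\Delta\psi=2a\Delta V+4\partial_aV$. Hence $0\le\Delta\psi+D\cdot\Sigma\le2a\,\mathcal HV$. ∎

### 6.3 The linear bound

**Lemma 6.3.** *We have $Q\le2a(h+s)\tau(r)$ on $\mathcal M$.*

*Proof.* We first show that
$$
\limsup_{r+s\to\infty}\bigl[Q-2a(h+s)\tau(r)\bigr]\le0.\tag{6.3}
$$
If $s\ge N+r$, then $Q\le2a\le2as\tau(r)$ by (6.1) and Lemma 6.1. So consider a sequence with $s<N+r$. Along it $|p^+|\ge r\to\infty$, and we may assume that $|p^-|$ is either bounded or tends to infinity.

If $|p^-|$ is bounded, then so are $|q|$ and $|s-a|$. Thus $2as\tau(r)\ge2a-O(1)$, while $Q\le\log\Phi(2a)+O(1)$. The difference tends to $-\infty$, because $e^{-R}\Phi(R)\to0$ as $R\to\infty$.

Suppose that $|p^-|\to\infty$. The uniform convergence $K_Rf\to f$ gives
$$
U(p^\pm)=\log\Phi(|p^\pm|)+u(\hat p^\pm)+o(1),\qquad\hat p:=p/|p|.
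$$
Put $\bar r:=(|p^+|+|p^-|)/2$. Reflecting $p^-$ in $e^\perp$ and using the triangle inequality shows that $\bar r\ge r$. As $|p^+|^2-|p^-|^2=4as$, the concavity of $\rho$ yields
$$
\log\frac{\Phi(|p^+|)}{\Phi(|p^-|)}\le(|p^+|-|p^-|)\rho(\bar r)=2as\,\tau(\bar r)\le2as\,\tau(r).
$$
Moreover, since $|\hat p^+-\hat p^-|\le2$,
$$
4a^2=(|p^+|-|p^-|)^2+|p^+||p^-|\,|\hat p^+-\hat p^-|^2\ge\bar r^2|\hat p^+-\hat p^-|^2 .
$$
So $u(\hat p^+)-u(\hat p^-)\le2ah/r=2ah\tau(r)+o(1)$. This proves (6.3).

For $0<\alpha\le1$ let $V_\alpha:=(h+\alpha s)\tau(r)$. Then $V_\alpha+z\cdot\nabla V_\alpha=(h+\alpha s)\rho'>0$, and (6.2) gives
$$
\mathcal HV_\alpha=-2(1-\alpha)(h+\alpha s)\tau\rho'-2s(h+\alpha s)^2|\nabla_q\tau|^2.\tag{6.4}
$$

Suppose that $Q-2aV_1$ takes a value $2m>0$. By (6.3), there is $R$ such that this function is at most $m$ wherever $r+s\ge R$. For $\alpha<1$ close to $1$, the maximum of $Q-2aV_\alpha$ over the compact set $\{r+s\le R\}$ is then positive and attained where $r+s<R$. Also $a>0$ there, since the function vanishes at $a=0$. As $\mathcal HV_\alpha<0$, this contradicts Lemma 6.2. ∎

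### 6.4 Proof of Theorem 3.2

Take $s=0$ and $p^\pm=\beta x^\pm$ with $x^\pm\in\mathbb S$. Then $r=\beta$ and $2a=\beta|x^+-x^-|$, so Lemma 6.3 gives $L(Kf)\le\theta h$.

The cubic gain comes from the last term in (6.4). That term vanishes when $s=0$ or $q=0$, and we perturb $V_1$ so as to compensate on this set. Let $h\le h_0$, $t:=s/h$ and $\delta:=\frac12e^{-\beta^2}$, and define
$$
V:=V_1-\epsilon h^3g,\qquad g(z,t):=e^{-r^2}(1+A|q|^2)\,\frac{1+A't}{(1+t)^2}-\delta .
$$
The constants $A,A',\epsilon>0$ will be chosen in this order. The set $\mathcal K:=\{(z,t):t\ge0,\ g\ge0\}$ is compact. Expanding in $\epsilon$, we find on $\mathcal K$ that
$$
\mathcal HV=-h^3\bigl[G+\epsilon\,\mathcal Lg+O(\epsilon^2)\bigr],\tag{6.5}
$$
uniformly in $h\le h_0$. Here $G:=2t(1+t)^2|\nabla_q\tau|^2$ and
$$
\mathcal Lg:=\Delta g+\frac2a\partial_ag+2\tau(g+z\cdot\nabla g)+2(1+t)\rho'\,\partial_tg-4h^2t(1+t)\nabla_q\tau\cdot\nabla_qg .
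$$
Both functions are continuous on $\mathcal K\times[0,h_0]$.

By Lemma 6.1, $G$ vanishes only where $q=0$ or $t=0$. The last term of $\mathcal Lg$ vanishes there too. We now arrange that $\mathcal Lg>0$ at all such points of $\mathcal K$.

- At $q=0$, the bounds $g\ge0$, $r\tau\le1$ and $0<\rho'\le1$ give
$$
\mathcal Lg\ge(g+\delta)\bigl[2A(N-1)+4r^2-2(N+2)-4r-4\bigr].
$$
This is positive for $A:=N+5$, whatever the value of $A'$.
- The set $\mathcal K\cap\{t=0\}$ is compact and does not depend on $A'$. On it, $\mathcal Lg$ equals $2A'\rho'(g+\delta)$ plus a continuous function independent of $A'$. So $\mathcal Lg>0$ there once $A'$ is large.

By compactness there is $c>0$ such that $\mathcal Lg\ge c$ wherever $G\le c$. For small $\epsilon$, independent of $h\le h_0$, (6.5) therefore gives $\mathcal HV<0$ on all of $\mathcal K$. Decreasing $\epsilon$, we also have on $\mathcal K$ that
$$
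V+z\cdot\nabla V=h\bigl[(1+t)\rho'-\epsilon h^2(g+z\cdot\nabla g)\bigr]>0 .
$$

By Lemma 6.3, $Q-2aV\le2a\epsilon h^3g$. If $Q-2aV$ were positive somewhere, it would attain its maximum at a point with $g>0$ and $a>0$, contradicting Lemma 6.2. Hence $Q\le2aV$ on $\mathcal M$.

At $s=0$ and $r=\beta$ we have $g\ge\delta$. Therefore
$$
L(Kf)\le\theta h-\epsilon\delta\beta h^3\le\frac{\theta h}{\sqrt{1+\kappa h^2}},\qquad\kappa:=\frac{2\epsilon\delta\beta}{\theta}.\qquad∎
$$
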